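# At most eight parameters: degree-independent unlikely intersections for $z^d+t$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu proved that if $a^d\ne b^d$, then the number of $t\in\mathbb C$ for which $a$ and $b$ are both preperiodic under $z^d+t$ is bounded in terms of $d$. We bound it by an effectively computable absolute constant. For all large $d$ the number is at most $8$, and at most $4$ if $d$ is odd. Both values are attained for infinitely many $d$. For large $d$ we also prove the sharp bounds $8d$ and $4d$ on the number of common preperiodic points of two distinct maps $z^d+t_1$ and $z^d+t_2$.

## 1. Introduction

Let $d\ge2$ and $f_t(z)=z^d+t$. Let $\operatorname{Prep}(f_t)\subset\mathbb C$ be the set of points with finite forward orbit. Put
$$S_{a,b}=\{t\in\mathbb C: a,b\in\operatorname{Prep}(f_t)\},$$
$$M(d)=\sup_{a^d\ne b^d}|S_{a,b}|,\qquad M^*(d)=\sup_{t_1\ne t_2}|\operatorname{Prep}(f_{t_1})\cap\operatorname{Prep}(f_{t_2})|,$$
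where the suprema are taken over complex numbers.

### Previous results

Answering a question of Zannier, Baker and DeMarco [BD] proved that $S_{a,b}$ is finite if and only if $a^d\ne b^d$. Fu [Fu, Theorem 1.1] proved that $M(d)<\infty$ for each $d$. His bound depends on $d$, and it is not explicit because the proof uses a compactness argument.

DeMarco, Krieger and Ye [DKY] proved that $M^*(2)<\infty$. They conjectured a bound of this kind for all pairs of rational maps of a given degree with different sets of preperiodic points. In 2026 the conjecture was proved for polynomials by Gong and Yap [GY], and in general by Ji and Yap [JY] and by DeMarco and Mavraki [DM]. Distinct maps $f_t$ have distinct sets of preperiodic points (see [Fu, §1]), so $M^*(d)<\infty$ for each $d$.

All these bounds depend on the degree. To my knowledge, it was not known whether $M(d)$ is bounded, or how fast $M^*(d)$ grows.

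### New results

Set
$$N_d=\begin{cases}8&\text{if $d$ is even},\\4&\text{if $d$ is odd}.\end{cases}$$

**Theorem A.** *There are effectively computable absolute constants $C$ and $d_0$ with the following properties.*

1. *$M(d)\le C$ for every $d\ge2$.*
2. *$M(d)\le N_d$ and $M^*(d)\le N_d\,d$ for every $d\ge d_0$.*
3. *Both inequalities in (2) are equalities if $d\ge d_0$ is divisible by $8$ or by $9$. For every $d\ge7$ we have $M(d)\ge\frac34N_d$ and $M^*(d)\ge\frac34N_d\,d$.*

In particular,
$$\limsup_{d\to\infty}M(d)=\limsup_{d\to\infty}\frac{M^*(d)}d=8 .$$
Using [GY] for $d<d_0$, we also find that $M^*(d)/d$ is bounded over all $d\geq 2$. For general polynomials of degree at most $d$, the corresponding count can exceed $d^2$ [DH].

Part (2) follows from a statement about small points. Let $h$ be the absolute logarithmic Weil height, and let $\hat h_t(z)=\lim_n d^{-n}h(f_t^n(z))$ be the canonical height.

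**Theorem B.** *There are effectively computable absolute constants $\varepsilon>0$ and $d_0$ such that the following hold for $d\ge d_0$.*

1. *If $a,b\in\overline{\mathbb Q}$ and $a^d\ne b^d$, then at most $N_d$ parameters $t\in\overline{\mathbb Q}$ satisfy*
$$\hat h_t(a)+\hat h_t(b)\le\frac\varepsilon d\bigl(1+\max\{h(a),h(b)\}\bigr).$$
2. *If $t_1,t_2\in\overline{\mathbb Q}$ are distinct, then at most $N_d\,d$ points $z\in\overline{\mathbb Q}$ satisfy*
$$\hat h_{t_1}(z)+\hat h_{t_2}(z)\le\frac\varepsilon d\Bigl(1+\frac{\max\{h(t_1),h(t_2)\}}d\Bigr).$$

The threshold in (1) is optimal up to the value of $\varepsilon$ (Remark 6.1). The main new ingredient is a height bound for linear relations among $d$-th roots.

**Theorem C.** *There is an effectively computable absolute constant $C_0$ with the following property. Let $d\ge C_0$. Let $T$ and $c_j,x_j,\alpha_j$ $(1\le j\le4)$ be algebraic numbers, with the $c_j$ distinct and the $\alpha_j$ not all zero. If*
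$$x_j^d=T-c_j\quad(1\le j\le4),\qquad \sum_{j=1}^4\alpha_jx_j=0,$$
*then*
$$h(T)\le C_0\bigl(d+d\max_jh(\alpha_j)+\max_jh(c_j)\bigr).$$

I have not computed $d_0$, and the proof would give a very large value. For $d<d_0$ the bound $N_d$ is not claimed. In that range we use the explicit estimate $M(d)\le\exp(110d^2)$, proved in §7.

### Method

For $t\in S_{a,b}$, the point $(x,y)=(f_t(a),f_t(b))$ lies on the fixed line $x-y=a^d-b^d$. Moreover, $x^d$ and $y^d$ differ from $a^d$ by numbers of comparatively small height. Two such parameters give a relation $x-y-x'+y'=0$, and Theorem C then bounds $h(a)$ absolutely. At a suitable complex embedding, $|x|$ and $|y|$ must therefore each be close to one of two values. This gives four pairs of circles, and each pair meets in at most two points.

The proof of Theorem C follows the Thue–Siegel–Roth method as organized in Bombieri's proof of Vojta's inequality [BG, Chapter 11]. It was suggested by Rémond's generalized Vojta inequality [R] and by the bounded height theorem of Amoroso, Masser and Zannier [AMZ] for sums of $n$-th powers on a fixed curve. The argument with circles is in the spirit of the work of Beukers and Zagier [BZ] on small points on lines.

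## 2. Notation and tools

All constants implied by $O(\cdot)$ and $\gg$ are absolute and effectively computable.

We work in a number field $K$ containing the numbers under discussion, and enlarge it when needed. Its absolute values $|\cdot|_v$ extend the standard ones on $\mathbb Q$. The symbol $\sum_v$ denotes the sum over all places **with weights** $[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Thus $\sum_v\log|x|_v=0$ for $x\ne0$, and $h(x)=\sum_v\log\max\{1,|x|_v\}$. We freely use
$$h(x\pm y)\le h(x)+h(y)+\log2,\qquad h(xy)\le h(x)+h(y),\qquad h(x^k)=|k|\,h(x).$$

For a nonzero polynomial or vector $F$, let $|F|_v$ be the largest absolute value of a coefficient, and put $h(F)=\sum_v\log|F|_v$. We need three standard results.

**Lemma 2.1 (absolute Siegel lemma).** *Let $p<q$. Any $p$ linear forms in $q$ variables over $\overline{\mathbb Q}$, each of height at most $A$, have a nontrivial common zero over $\overline{\mathbb Q}$ of height at most $\frac p{q-p}(A+\log q)+\log q$.*

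This is [DP, Lemme 4.7], combined with Hadamard's bound for the height of the solution space.

**Lemma 2.2 (Gelfond; [BG, Theorem 1.6.13]).** *If $G=G_1\cdots G_r\neq0$ and the partial degrees of $G$ have sum $D$, then $\sum_i h(G_i)\le h(G)+D\log2$.*

**Lemma 2.3 (Roth's lemma in two variables; [BG, Lemma 6.3.7]).** *For every $\gamma>0$ there is an effectively computable $A(\gamma)$ with the following property. Let $0\ne R\in\overline{\mathbb Q}[X,Z]$ have partial degrees at most $r_1,r_2$, where $r_1,r_2$ are positive integers. Let $\theta_1,\theta_2\in\overline{\mathbb Q}$. Suppose that*
$$r_1\ge A(\gamma)\,r_2,\qquad r_i\,h(\theta_i)\ge A(\gamma)\,(h(R)+r_1)\quad(i=1,2).$$
*Then some monomial $(X-\theta_1)^i(Z-\theta_2)^k$ with $i/r_1+k/r_2<\gamma$ occurs in the Taylor expansion of $R$.*

## 3. Proof of Theorem C

Put
$$B=1+\max_jh(\alpha_j)+\frac1d\max_jh(c_j),\qquad \tau=\frac{h(T)}d .$$
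We assume $d\ge C_0$ and $\tau>C_0B$, and derive a contradiction when $C_0$ is large enough. No implied constant depends on $C_0$.

### Step 0. Set-up

Since $h(T)>h(c_j)$, no $x_j$ is zero. For $i\ne j$ we have $(x_i/x_j)^d=1+(c_j-c_i)/(T-c_j)$. Hence
$$h(x_j)=\tau+O(B),\qquad h(x_i/x_j)=\tau+O(B)\quad(i\ne j).\tag{3.1}$$
A relation with exactly two nonzero terms would give $h(x_i/x_j)\le 2B$ for some $i\neq j$. So at least three of the $\alpha_j$ are nonzero, and we may assume $\alpha_1\alpha_2\alpha_4\ne0$.

Put $\beta_i=-\alpha_i/\alpha_4$ for $i\le3$, and
$$L_1=X_1,\quad L_2=X_2,\quad L_3=X_3,\quad L_4=\beta_1X_1+\beta_2X_2+\beta_3X_3 .$$
These forms are pairwise non-proportional, and $L_j(x_1,x_2,x_3)=x_j$.

Let $\epsilon_v=2$ if $v$ is archimedean and $\epsilon_v=1$ otherwise. Define
$$\kappa_v=\epsilon_v\max\bigl\{1,\ |\beta_1|_v^{-1},\ |\beta_i|_v,\ |c_i|_v^{1/d},\ |c_i-c_j|_v^{-1/d}\bigr\},$$
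where the maximum runs over all admissible indices, with $i\ne j$. Then
$$\sum_v\log\kappa_v=O(B).\tag{3.2}$$

For $j\le3$, a *$j$-monomial* is a monomial in $L_1,L_2,L_3,Z-c_j$. A *$4$-monomial* is a monomial in $L_4,L_2,L_3,Z-c_4$. For each $j$, the $j$-monomials form a basis of $\overline{\mathbb Q}[X_1,X_2,X_3,Z]$. The substitutions $Z=(Z-c_j)+c_j$ and $X_1=(L_4-\beta_2L_2-\beta_3L_3)/\beta_1$ give the following estimate.

**(3.3)** *If an ordinary monomial of degree $m$ in $\mathbf X=(X_1,X_2,X_3)$ and degree at most $n$ in $Z$ is expanded in $j$-monomials, then each coefficient has $v$-adic absolute value at most $\kappa_v^{O(m+dn)}$.*

The *weight* of a $j$-monomial is the exponent of $L_j$ plus $d$ times the exponent of $Z-c_j$.

Let $G\ne0$ be homogeneous of degree $m(G)$ in $\mathbf X$, and let $n(G)$ be its degree in $Z$. Let $\nu_j(G)$ be the least weight of a $j$-monomial occurring in $G$. Define the *excess* and the *size* of $G$ by
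$$E(G)=\sum_{j=1}^4\nu_j(G)-m(G)-d\,n(G),\qquad s(G)=m(G)+d\,n(G)+\frac{h(G)}B .$$
The functions $m,n,\nu_j$, and hence $E$, are additive on products.

### Step 1. An irreducible polynomial with large excess

We look for $G\neq0$ with $m(G)=6d$, $n(G)\le17$, and $\nu_j(G)\ge6d$ for all $j$. There are $18J$ unknown coefficients, where $J=\binom{6d+2}2$.

Fix $j$ and $0\le k\le5$. Among the $j$-monomials in which $Z-c_j$ has exponent $k$, we must exclude those not divisible by $L_j^{(6-k)d}$. Their number is
$$J-\binom{kd+2}2\le\Bigl(1-\frac{k^2}{36}\Bigr)J .$$
The total number of linear conditions is therefore at most
$$4\Bigl(6-\frac{55}{36}\Bigr)J=\frac{161}{162}\cdot18J .$$
By (3.2) and (3.3), each condition has height $O(dB)$. Lemma 2.1 gives a solution $G$ with
$$h(G)=O(dB),\qquad E(G)\ge24d-6d-17d=d .$$

Write $G=G_1\cdots G_r$ with each $G_i$ irreducible over $\overline{\mathbb Q}$. Each $G_i$ is homogeneous in $\mathbf X$. We have $\sum E(G_i)\ge d$, and Lemma 2.2 gives $\sum s(G_i)=O(d)$. So some irreducible factor $F$ satisfies
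$$E(F)\ge\gamma\,s(F)>0,\tag{3.4}$$
where $\gamma>0$ is an absolute constant.

From now on $m,n,\nu_j,E,s$ refer to $F$. If $n=0$, then $\nu_j$ is the multiplicity of $L_j$ as a factor of $F$. The $L_j$ are pairwise non-proportional, so this would give $E\le0$. Hence $n\ge1$, and
$$s\ge d.\tag{3.5}$$

### Step 2. The polynomial $F$ vanishes to high order

Expand
$$F(x_1+U_1,\,x_2+U_2,\,x_3,\,T+W)=\sum\phi_{i_1i_2k}\,U_1^{i_1}U_2^{i_2}W^k .$$
This polynomial is nonzero, because $F$ is homogeneous in $\mathbf X$ and $x_3\ne0$. Let $w$ be the least value of $i_1+i_2+dk$ with $\phi_{i_1i_2k}\ne0$, and let $\phi\neq 0$ be a coefficient attaining it. Both $w$ and the $\nu_j$ are at most $m+dn\le s$. We claim that
$$w\ge\gamma s/8.\tag{3.6}$$

Put $\rho_v=\max\{1,|T|_v\}^{1/d}$ and $\delta_{i,v}=\min\{1,|x_i|_v\}$. By (3.1),
$$\sum_v\log\rho_v=\tau,\qquad\sum_v\log\delta_{i,v}=-h(x_i)=-\tau+O(B).\tag{3.7}$$

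Fix $v$ and omit it from the notation. From $x_i^d=T-c_i$ we get $|x_i|\le\kappa\rho$, and hence $|x_i|\le\kappa\rho\,\delta_i$. From $x_i^d-x_j^d=c_j-c_i$ we get $\max\{\delta_i,\delta_j\}\ge\kappa^{-1}$ whenever $i\ne j$. Now choose $j$ with $\delta_j$ minimal. Then
$$\delta_i\ge\kappa^{-1}\qquad(i\ne j).\tag{3.8}$$

Let $U_1,U_2,W\in\mathbb C_v$ satisfy $|U_1|,|U_2|\le\delta_j$ and $|W|\le\delta_j^d$. At the point $(\mathbf X,Z)=(x_1+U_1,x_2+U_2,x_3,T+W)$ we have
$$|L_i|\le\kappa^2\rho\quad\text{for all }i,\qquad|L_j|\le\kappa^2\rho\,\delta_j,\qquad|Z-c_j|\le(\kappa^2\rho\,\delta_j)^d .$$
So every $j$-monomial occurring in $F$ has absolute value at most $(\kappa^2\rho)^{m+dn}\delta_j^{\nu_j}$ there.

There are $2^{O(s)}$ monomials, and $\kappa\ge2$ at archimedean places. By (3.3), the values of $F$ on this polydisc are therefore bounded by
$$|F|_v\,\kappa^{O(s)}\rho^{m+dn}\delta_j^{\nu_j}.$$
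Cauchy's inequality, which holds at every place, and then (3.8), give
$$|\phi|\le|F|_v\,\kappa^{O(s)}\rho^{m+dn}\delta_j^{\nu_j-w}\le|F|_v\,\kappa^{O(s)}\rho^{m+dn}\prod_{i=1}^4\delta_i^{\nu_i-w}.$$

Take logarithms and sum over $v$. The product formula, (3.2), (3.7) and $h(F)\le sB$ yield
$$0\le\Bigl(m+dn-\sum_i\nu_i+4w\Bigr)\tau+O(sB)=(4w-E)\,\tau+O(sB).$$
By (3.4), $4w\ge\gamma s-O(s/C_0)$. This proves (3.6).

### Step 3. Elimination of one variable

The polynomial $F_0(X,Y,Z)=F(X,Y,1,Z)$ is irreducible, and $h(F_0)=h(F)$. Put $\xi_1=x_1/x_3$ and $\xi_2=x_2/x_3$. Let $\omega$ be the order of vanishing at $(\xi_1,\xi_2,T)$, where $X-\xi_1$, $Y-\xi_2$, $Z-T$ are given weights $1,1,d$. By homogeneity, $\omega(F_0)=w$.

Let $e=\deg_YF_0\le s$ and $s^*=s\max\{1,e\}$. Define $R\in\overline{\mathbb Q}[X,Z]$ by
$$R=\begin{cases}F_0&\text{if }e=0,\\ \operatorname{Res}_Y(F_0,\partial F_0/\partial Y)&\text{if }e\ge1.\end{cases}$$
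Since $F_0$ is irreducible and the characteristic is zero, $R\ne0$. We claim that
$$\deg_XR\le2s^*,\qquad\deg_ZR\le2s^*/d,\qquad h(R)=O(s^*B),\qquad\omega(R)\gg s^*.\tag{3.9}$$

For $e=0$ this follows from (3.6) and the definition of $s$. Let $e\ge1$. Then $R$ is a Sylvester determinant of order $2e-1$. This gives the two degree bounds, and also
$$h(R)\le(2e-1)h(F)+O(e\log s)=O(s^*B).$$

For the last bound, write $F_0=\sum_lg_l(X,Z)(Y-\xi_2)^l$, so that $\omega(g_l)\ge w-l$. The resultant is unchanged by translating $Y$, so we may form the Sylvester matrix using powers of $Y-\xi_2$.

Every nonzero entry in the column belonging to $(Y-\xi_2)^i$ has the form $g_l$ or $(l+1)g_{l+1}$ with $l\le i$. Its order is therefore at least $\max\{0,w-i-1\}$. Hence
$$\omega(R)\ge\sum_{i=0}^{e-1}\max\{0,w-i-1\}\ge\frac w2\min\{e,\lfloor w/2\rfloor\}.$$
By (3.5) and (3.6), $w\ge2$ when $C_0$ is large, and $w\gg s\ge e$. So $\omega(R)\gg es$, which proves (3.9).

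### Step 4. Roth's lemma

Put $r_2=\lceil2s^*/d\rceil$ and $r_1=dr_2$. These bound the degrees of $R$ in $Z$ and $X$ respectively, and $r_1\le3s^*$ by (3.5). By (3.9), every monomial $(X-\xi_1)^i(Z-T)^k$ occurring in $R$ satisfies
$$\frac i{r_1}+\frac k{r_2}=\frac{i+dk}{r_1}\ge\frac{\omega(R)}{3s^*}\ge\gamma',$$
where $\gamma'>0$ is an absolute constant. On the other hand, by (3.1) and (3.9),
$$\frac{r_1}{r_2}=d\ge C_0,\qquad r_1h(\xi_1)\ge\frac{r_1\tau}2,\qquad r_2h(T)=r_1\tau,\qquad h(R)+r_1=O(r_1B).$$
Since $\tau>C_0B$, this contradicts Lemma 2.3 once $C_0$ is large enough. Theorem C is proved. ∎

## 4. Counting points on a line

**Proposition 4.1.** *There are effectively computable absolute constants $\eta\in(0,1)$ and $d_1$ with the following property. Let $d\ge d_1$, let $T,\Delta\in\overline{\mathbb Q}$ with $\Delta\ne0$, and put $H=d+h(T)$. Then at most $N_d$ pairs $(x,y)\in\overline{\mathbb Q}^2$ satisfy*
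$$x-y=\Delta,\qquad h(T-x^d)\le\eta H,\qquad h(T-y^d)\le\eta H .$$

*Proof.* We may assume $C_0\geq2$. Take $d_1\ge C_0$ and $\eta\le1/(2C_0)$. We will shrink $\eta$ and enlarge $d_1$ in Step 3, and no implied constant depends on them.

Suppose that $\Sigma$ is a set of $N_d+1$ such pairs. Let $\mathcal Z$ be the set of their coordinates, so that $|\mathcal Z|\le18$. The involution $\iota(x,y)=(-y,-x)$ preserves the line $x-y=\Delta$.

**Step 1: $H=O(d)$.** If $0\in\mathcal Z$, then $h(T)\le\eta H$, so $H\le2d$. Assume $0\notin\mathcal Z$. Choose $(x,y),(x',y')\in\Sigma$ with $(x',y')$ different from both $(x,y)$ and $\iota(x,y)$. Then
$$x-y-x'+y'=0.\tag{4.1}$$
The four terms are nonzero, and so are $x-y$, $x-x'$ and $x+y'$. Hence no nonempty proper subsum of (4.1) vanishes.

The numbers $x^d,y^d,x'^d,y'^d$ are not all equal. Otherwise $x,y,x',y'$ would have the same modulus $r$ in a complex embedding. The circles $|u|=r$ and $|u-\Delta|=r$ meet only in $x$ and $\Delta-x=-y$. So $x'$ would equal $x$ or $-y$, contrary to our choice.

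Group $x,y,x',y'$ according to their $d$-th powers, and choose a representative $x_j$ of each group. Then (4.1) becomes $\sum\alpha_jx_j=0$, where each $\alpha_j$ is a nonzero sum of at most three roots of unity. In particular $h(\alpha_j)\le\log3$. The numbers $c_j=T-x_j^d$ are distinct and have height at most $\eta H$.

If there are fewer than four groups, add further distinct $c_j\in\{0,1,2,3\}$, with $\alpha_j=0$ and with $x_j$ any $d$-th root of $T-c_j$. Theorem C gives
$$h(T)\le C_0(3d+\eta H)\le3C_0d+H/2 .$$
Hence $H\le(2+6C_0)d$.

It follows that for all $z,z'\in\mathcal Z$,
$$h(z)=O(1),\qquad h(z^d-z'^d)=O(\eta d+1).\tag{4.2}$$

**Step 2: choice of an embedding.** We say that we are in the *special case* if $d$ is odd and $\Sigma\cap\iota\Sigma\ne\emptyset$. Then $\mathcal Z$ contains some $z$ together with $-z$, and
$$2T=(T-z^d)+(T-(-z)^d).$$
So in the special case $h(T)=O(\eta d+1)$, and therefore $h(z^d)=O(\eta d+1)$ for every $z\in\mathcal Z$.

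Let $\mathcal A$ be the set of nonzero numbers of the form $z$ or $z\pm z'$, with $z,z'\in\mathcal Z$. Let $\mathcal B$ be the set of nonzero numbers of the form $z^d-z'^d$. In the special case, also put the nonzero numbers $z^d$ into $\mathcal B$. Both sets have $O(1)$ elements. Their elements have heights $O(1)$ and $O(\eta d+1)$ respectively.

For $\theta\in K^\times$, the mean of $\bigl|\log|\sigma\theta|\bigr|$ over the embeddings $\sigma\colon K\to\mathbb C$ is at most $2h(\theta)$. Sum this function over $\theta\in\mathcal A$, and separately over $\theta\in\mathcal B$. Each sum exceeds three times its mean for at most a third of the embeddings. So we can fix an embedding in which
$$\Lambda^{-1}\le|\theta|\le\Lambda\quad(\theta\in\mathcal A),\qquad e^{-\lambda d}\le|\theta|\le e^{\lambda d}\quad(\theta\in\mathcal B),\tag{4.3}$$
where $\Lambda\ge1$ is an absolute constant and $0<\lambda=O(\eta+1/d)$.

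**Step 3: circles.** Call $z\in\pm\mathcal Z$ *small* if $|z|^d<\frac12e^{-\lambda d}$, and *large* otherwise. By (4.3), two small elements of $\mathcal Z$ have the same $d$-th power, and hence the same modulus. If $z,z'\in\mathcal Z$ are large, then
$$|z'|^d\le|z|^d+e^{\lambda d}\le3e^{2\lambda d}|z|^d,$$
and the same holds with $z$ and $z'$ exchanged. All elements of $\mathcal Z$ have modulus at most $\Lambda$. So if $z,z'\in\pm\mathcal Z$ are both small or both large, then
$$\bigl||z|^2-|z'|^2\bigr|\le\vartheta,\qquad\text{where }\ \vartheta=2\Lambda^2\Bigl(2\lambda+\frac{\log3}d\Bigr).\tag{4.4}$$
Choose $\eta$ so small and $d_1$ so large that $6\Lambda^4\vartheta<1$.

The pairs in $\Sigma\cup\iota\Sigma$ fall into four types, according to which coordinates are small. We claim that each type contains at most two pairs.

Suppose that $(x_i,y_i)$, $i=1,2,3$, are distinct and of the same type. Consider the quadratic polynomial
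$$g(U)=\overline\Delta\,U(U-\Delta)-|x_1|^2(U-\Delta)+|y_1|^2U .$$
Since $\overline\Delta\,x_iy_i=|x_i|^2y_i-|y_i|^2x_i$, we have
$$g(x_i)=(|x_i|^2-|x_1|^2)\,y_i-(|y_i|^2-|y_1|^2)\,x_i .$$
By (4.4), $|g(x_i)|\le2\Lambda\vartheta$. The numbers $\Delta$ and $x_i-x_j$ ($i\neq j$) lie in $\pm\mathcal A$. Lagrange's formula for the leading coefficient of $g$ now gives
$$\Lambda^{-1}\le|\Delta|=\Biggl|\sum_{i=1}^3\frac{g(x_i)}{\prod_{j\ne i}(x_i-x_j)}\Biggr|\le6\Lambda^3\vartheta .$$
This contradicts $6\Lambda^4\vartheta<1$ and proves the claim. In particular $|\Sigma\cup\iota\Sigma|\le8$.

We now reach a contradiction in every case.

- If $d$ is even, then $|\Sigma|=9$.
- If $d$ is odd and we are not in the special case, then $|\Sigma\cup\iota\Sigma|=10$.
- In the special case, (4.3) shows that only $0$ can be small. So the only possible pairs with a small coordinate are $(0,-\Delta)$ and $(\Delta,0)$. By the claim there are at most two other pairs, whereas $|\Sigma|=5$. ∎

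## 5. Upper bounds in large degree

We have $|h(f_t(z))-d\,h(z)|\le h(t)+\log2$. Telescoping gives
$$|h(z)-\hat h_t(z)|\le r(t),\qquad\text{where }\ r(t)=\frac{h(t)+\log2}{d-1}.\tag{5.1}$$
Also $\hat h_t(f_t(z))=d\,\hat h_t(z)$, and $\hat h_t$ is nonnegative and vanishes at preperiodic points. Put $\varepsilon=\eta/6$.

**Proof of Theorem B(1).** By symmetry we may assume $h(a)\ge h(b)$. Put
$$T=a^d,\qquad\Delta=a^d-b^d,\qquad H=d+h(T).$$
The hypothesis on $t$ says that $\hat h_t(a)+\hat h_t(b)\le\varepsilon H/d^2$. By (5.1), the points $f_t^k(a)$ and $f_t^k(b)$ with $k=1,2$ have height at most $\varepsilon H+r(t)$. From $t=f_t(a)-T$ we get
$$(d-1)\,r(t)\le\varepsilon H+r(t)+h(T)+2\log2 ,$$
so $r(t)\le2H/(d-2)$.

The pair $(x,y)=(f_t(a),f_t(b))$ satisfies
$$x-y=\Delta,\qquad T-x^d=f_t(a)-f_t^2(a),\qquad T-y^d=f_t(a)-f_t^2(b).$$
The last two numbers have height at most $2\varepsilon H+O(H/d)$. This is at most $\eta H$ when $d_0\geq d_1$ is large enough. Since $x$ determines $t$, Proposition 4.1 finishes the proof. ∎

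**Proof of Theorem B(2).** Assume $h(t_1)\ge h(t_2)$. Put
$$T=-t_1,\qquad\Delta=t_1-t_2,\qquad H=d+h(T).$$
Then $r(t_i)\le H/(d-1)$ and $\hat h_{t_i}(z)\le\varepsilon H/d^2$ for $i=1,2$. The pair $(x,y)=(f_{t_1}(z),f_{t_2}(z))$ satisfies
$$x-y=\Delta,\qquad T-x^d=-f_{t_1}^2(z),\qquad T-y^d=y-x-f_{t_2}^2(z).$$
By (5.1), the last two numbers have height at most $3\varepsilon H+O(H/d)$, which is at most $\eta H$ for large $d$. Each value of $x$ comes from at most $d$ points $z$, so Proposition 4.1 finishes the proof. ∎

**Proof of Theorem A(2).** For algebraic $a,b$ or $t_1,t_2$, Theorem B bounds the number of algebraic solutions. We reduce to this case by specialization.

Let $a,b\in\mathbb C$ with $a^d\ne b^d$, and let $t_1,\dots,t_k\in S_{a,b}$ be distinct. Consider the $\mathbb Q$-algebra generated by these numbers and by the inverses of $a^d-b^d$ and of all $t_i-t_j$ with $i\neq j$. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$.

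Each preperiodicity relation is a polynomial equation over $\mathbb Z$, so the homomorphism preserves it. We obtain algebraic $a,b$ with $a^d\ne b^d$, and $k$ distinct algebraic elements of $S_{a,b}$. Hence $k\le N_d$. The same argument applies to any finite set of common preperiodic points of two distinct maps. ∎

## 6. Sharpness

We prove Theorem A(3). Let $k\ge7$ be a divisor of $d$, and let $\mu_d$ be the group of $d$-th roots of unity. Put
$$\xi=e^{2\pi i/k},\qquad\beta=\xi+\xi^{-1}-1\in(0,1),\qquad\Omega=\mu_d\cup\beta\mu_d,$$
$$\mathcal U=\{(u,u')\in\Omega^2:u-u'=1-\xi\}.$$
Choose $\lambda\in\mathbb C$ with $\lambda^{d-1}(1-\beta^d)=1-\xi$. Set $a=\lambda$ and $b=\lambda\beta$, so that $a^d-b^d=\lambda(1-\xi)\ne0$.

**Parameters.** For $(u,u')\in\mathcal U$, let $t=\lambda u-\lambda^d$. Then $f_t$ maps $a\mu_d$ to $\lambda u$ and $b\mu_d$ to $\lambda u'$. So $f_t$ maps the finite set $\lambda\Omega$ into itself, and $t\in S_{a,b}$. Hence $M(d)\ge|\mathcal U|$.

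**The size of $\mathcal U$.** By the definition of $\beta$, the set $\mathcal U$ contains
$$(1,\xi),\qquad(\xi^{-1},\beta),\qquad(\xi\beta,\xi^2).$$
In two cases we find a fourth pair.

- If $k=8$, then $\beta(\xi^{-1}+1+\xi)=(\sqrt2-1)(\sqrt2+1)=1$. Multiplying by $1-\xi$ shows that $(\xi^{-1}\beta,\xi^2\beta)\in\mathcal U$.
- If $k=9$, then $\beta(1+\xi)=\xi^{-1}(1+\xi^3)=-\xi^5$. Multiplying by $-\xi^4(1-\xi)$ shows that $(\xi^6\beta,\xi^4\beta)\in\mathcal U$.

If $d$ is even, then $\mathcal U$ is stable under $(u,u')\mapsto(-u',-u)$. This gives pairs with first coordinates $-\xi$, $-\beta$, $-\xi^2$, and also $-\xi^2\beta$ if $k=8$, or $-\xi^4\beta$ if $k=9$. In each case all the listed first coordinates are distinct.

Taking $k=d$ gives $|\mathcal U|\ge\frac34N_d$ for every $d\ge7$. Taking $k=8$ or $k=9$ gives $|\mathcal U|\ge N_d$ whenever $8\mid d$ or $9\mid d$.

**Common preperiodic points.** Let $t_1=\lambda\xi^{-1}-\lambda^d$ and $t_2=\lambda-\lambda^d$. These are two of the parameters above, so both maps send $\lambda\Omega$ into itself. Also $t_1-t_2=\lambda\xi^{-1}(1-\xi)$.

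For $(u,u')\in\mathcal U$, every solution of
$$z^d=\lambda\xi^{-1}u'-t_2\tag{6.1}$$
satisfies $f_{t_1}(z)=\lambda\xi^{-1}u\in\lambda\Omega$ and $f_{t_2}(z)=\lambda\xi^{-1}u'\in\lambda\Omega$. So $z$ is preperiodic for both maps. The right side of (6.1) is nonzero, because
$$\Bigl|\frac{t_2}\lambda\Bigr|=\frac{|\xi-\beta^d|}{1-\beta^d}>1\ge|u'| .$$
Hence $M^*(d)\ge|\mathcal U|\,d$. Together with Theorem A(2), this proves Theorem A(3). ∎

**Remark 6.1.** In Theorem B(1), $\varepsilon$ cannot be replaced by $3$. Take any nonzero algebraic $a$, and take $b$ with $b^d=a^d-1$. For each of the $d$ parameters $t=\zeta a-a^d$ with $\zeta\in\mu_d$, the point $a$ is preperiodic and $h(t)\le d\,h(a)+\log2$. By (5.1),
$$\hat h_t(b)=\frac1d\,\hat h_t(\zeta a-1)\le\frac3d\,(1+h(a)).$$

## 7. An explicit bound in every degree

Theorem A(2) and Fu's theorem already show that $\sup_dM(d)<\infty$. The next result makes this bound effective. It proves Theorem A(1) with $C=\exp(110d_0^2)$.

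**Proposition 7.1.** *$M(d)\le\exp(110d^2)$ for every $d\ge2$.*

*Proof.* By the specialization argument of §5, we may assume that $a$ and $b$ are algebraic. Then $S=S_{a,b}$ is a finite set of algebraic numbers [BD]. Put
$$N=|S|,\qquad\Delta=a^d-b^d,\qquad h(a,b)=\sum_v\log\max\{1,|a|_v,|b|_v\}.$$
We may assume $N\ge8d(48d^2)^2$, since otherwise the bound holds.

**A height bound.** Theorems 1.2 and 1.3 of [Fu] together state that, for $0<\delta<4d$,
$$\frac{h(a,b)}{12d^2}-1\le\Bigl(\delta+\frac{8d/\delta-2}N\Bigr)\bigl(h(a,b)+5\bigr).$$
Taking $\delta=1/(48d^2)$ gives $h(a,b)\le24d^2+5$.

**Bounds on orbits.** Let $t\in S$. Let $z$ be a point of largest $v$-adic absolute value in the orbit of $a$. The identity $z^d=a^d+f_t(z)-f_t(a)$ shows that $|z|_v\le\max\{1,|a|_v\}$ if $v$ is finite. If $v$ is archimedean, it gives $|z|_v^d\le|a|_v^d+2|z|_v$, so $|z|_v\le3\max\{1,|a|_v\}$. The same bounds hold for $b$.

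Let $\rho_v=\max\{1,|a|_v,|b|_v\}$ at finite places, and six times this at archimedean places. Put
$$\ell=\sum_v\log\rho_v=h(a,b)+\log6\le24d^2+7 .$$
The polynomials $p_k(X)=f_X^{k+1}(a)$ and $q_k(X)=f_X^{k+1}(b)$ are monic of degree $d^k$. On $S$, both $|p_k|_v$ and $|p_k-q_k|_v$ are at most $\rho_v$. Since $p_0-q_0=\Delta$, we get $h(\Delta)\le\ell$.

From $p_{k+1}-q_{k+1}=p_k^d-q_k^d$ and induction, $p_k-q_k$ has degree $d^k-1$ and leading coefficient $d^k\Delta$.

Let $D=d^k$ be the least power of $d$ with $\log D\ge2\ell+1$. Then
$$D\le d\,e^{2\ell+1},\qquad h(D\Delta)\ge\log D-h(\Delta)\ge\ell+1.\tag{7.1}$$
The polynomial $g=(p_k-q_k)/(D\Delta)$ is monic of degree $D-1$, and $|g|_v\le\rho_v/|D\Delta|_v$ on $S$.

**A Vandermonde determinant.** For $0\le i<N$, write $i=\sum_j i_jd^j$ in base $d$. Define
$$P_i=\prod_jp_j^{\,i_j},\qquad m_i=\Bigl\lfloor\frac i{D-1}\Bigr\rfloor,\qquad Q_i=g^{m_i}P_{i-m_i(D-1)} .$$
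Both $P_i$ and $Q_i$ are monic of degree $i$. The digit sum of $i$ is at most $\mu=d(1+2\log N)$, so $|P_i|_v\le\rho_v^\mu$ on $S$.

The Vandermonde determinant $V\ne0$ of $S$ equals both $\det(P_i(t))_{i,t}$ and $\det(Q_i(t))_{i,t}$. Use the first expression if $|D\Delta|_v\le1$, and the second otherwise. This gives
$$|V|_v\le\rho_v^{N\mu}\Bigl(\frac{\rho_v}{\max\{1,|D\Delta|_v\}}\Bigr)^{\sum m_i}$$
at finite places, and the same bound multiplied by $N!$ at archimedean places. The product formula and (7.1) yield
$$\frac{N(N-1)}{2D}-N\le\sum_im_i\le N\log N+N\mu\ell .$$
Therefore
$$N-1\le6Dd\ell\,(1+\log N)\le12Dd\ell\sqrt N,$$
and so $\sqrt N\le13d^2\ell\,e^{2\ell+1}$. Since $\ell\le24d^2+7\le26d^2$, we conclude that
$$\log N\le96d^2+30+2\log(338d^4)\le110d^2 .\qquad∎$$
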